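\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathbb T}
\newcommand{\GG}{\mathbb G}
\newcommand{\OO}{\mathcal O}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Sc}{Sc}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\gr}{gr}
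\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\step}[1]{\par\smallskip\noindent\emph{#1}\ }
\setlist{itemsep=2pt,topsep=4pt}
\title{Finite Time Singularities of the K\"ahler--Ricci Flow\\
with One-Dimensional Fibres are of Type~I}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
In every dimension, a finite-time singularity of the K\"ahler--Ricci flow
on a compact K\"ahler manifold is shown to be of Type~I near each fibre of
dimension at most one of the limiting contraction. This covers collapsing
conic bundles with arbitrary discriminant, double lines included, and it
fails for two-dimensional fibres. We also determine when collapse alone
forces the Type~I bound: for $n\ge2$, all flows on $n$-folds whose volume
vanishes to order $k\ge1$ are of Type~I exactly when $n=2$ or
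$(n,k)=(3,1)$.
\end{abstract}

\section{Introduction}

On a compact K\"ahler surface, all finite-time singularities of the
K\"ahler--Ricci flow are now known to be of Type~I. The non-collapsing case
is due to Conlon--Hallgren--Ma \cite{CHM}, and the collapsing case to
Cifarelli--Conlon--Hallgren--Zhang \cite{CCHZ}, Xu--Zhang \cite{XZ} and
Xu--Zhou \cite[Theorem~1.1]{XuZhou}. In higher dimensions Jian--Song
\cite{JSI} proved the Type~I bound for the scalar curvature, while the bound
for the full curvature tensor fails on some Fano threefolds \cite{MT}. For
collapsing flows without symmetry, the latter bound is known on bundles with
fibre $\PP^1$ \cite{JSF1} or a K\"ahler--Einstein Fano manifold
\cite{JSF2}. These results treat singular fibres only on surfaces.

Let $(X,\omega_0)$ be a connected compact K\"ahler manifold of dimension
$n\ge2$, and consider the maximal solution of
\begin{equation}\label{eq:krf}
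 \partial_t\omega(t)=-\Ric(\omega(t)),\qquad \omega(0)=\omega_0,\qquad
 0\le t<T<\infty .
\end{equation}
By Hacon--Xie \cite[Theorem~1.4]{HX}, the class $[\omega_0]-2\pi Tc_1(X)$
is the pullback of a K\"ahler class under a holomorphic surjection
$\Phi:X\to Y$ with connected fibres onto a normal K\"ahler space. The volume
is comparable to $(T-t)^k$, where $k=n-\dim Y$. Our first result says that
what matters in the surface theorem is the dimension of the fibres. Two
manifolds fibred in conics, with a double line over the origin, enter its
statement:
\begin{align*}
 Q_3&=\{x_0^2+z_1x_1^2+z_2x_2^2=0\}\subset\PP^2\times\C^2,\\
 Q_4&=\{x_0^2+z_1x_1^2+2z_3x_1x_2+z_2x_2^2=0\}\subset\PP^2\times\C^3 .
\end{align*}

\begin{theorem}\label{thm:main}
Let $K\subset Y$ be a compact set such that $\dim\Phi^{-1}(y)\le1$ for all
$y\in K$. Then there is $C<\infty$ with
\begin{equation}\label{eq:typeI}
 \sup_{\Phi^{-1}(K)}|\Rm(\omega(t))|\le\frac{C}{T-t},\qquad 0\le t<T .
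\end{equation}
For $x\in\Phi^{-1}(K)$, the spaces $(X,\omega(t)/(T-t),x)$ subconverge
smoothly, along any sequence $t\nearrow T$, to a complete K\"ahler--Ricci
shrinker. Its complex manifold depends only on the germ of $\Phi$ over
$\Phi(x)$, and is the product of some $\C^d$ with one of
\[
 \{\mathrm{pt}\},\qquad \Bl_0\C^2,\qquad \PP^1,\qquad
 \Bl_p(\PP^1\times\C),\qquad Q_3,\qquad Q_4 .
\]
\end{theorem}

The second result gives the full range in which the collapsing theorem of
\cite{CCHZ,XZ,XuZhou} holds with no assumption on the special fibres.

\begin{theorem}\label{thm:range}
Let $n\ge2$ and $1\le k\le n$. Every solution of \eqref{eq:krf} in dimension
$n$ with volume comparable to $(T-t)^k$ is of Type~I if and only if $n=2$ or
$(n,k)=(3,1)$.
\end{theorem}

\begin{remark}
The case $(3,1)$ allows fibres of dimension two. Our Type~II example for
$(3,2)$ is a pencil of cubic surfaces, so the bound on the fibre dimension
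in Theorem~\ref{thm:main} is optimal. We do not classify the germs with
larger fibres that are of Type~I.
\end{remark}

The three proofs for collapsing surfaces use the orbifold structure of
four-dimensional limits, intersection forms, and the classification of
shrinker surfaces. Xu--Zhou remove orbifold points by a symplectic filling
obstruction. The papers \cite{CCHZ,XZ} compare intersection matrices, and
\cite{CCHZ} then uses that the smooth models have Gaussian density above
$1/2$. These tools are not available here. In particular the shrinkers on
$Q_3$ and $Q_4$ have density below $1/2$ (Remark~\ref{rem:density}).

We work instead with anticanonical rings. The ring of a tangent flow is
obtained from the ring of the germ by two degenerations. The first is
canonical and the second can be made equivariant. For our germs, normality
and a barycentre identity then leave only one possibility, which is smooth.
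Smoothness of the tangent flows does not by itself give \eqref{eq:typeI},
because curvature may concentrate at moving points. We therefore carry out
the analysis for local limits of the flow as well, and conclude by
considering the last scale at which the flow resembles a model.

The analytic inputs are Bamler's theory \cite{Bam1,Bam2,Bam3}, the estimates
of Jian--Song \cite{JSI,JSII}, and the algebraicity of singular shrinkers
proved by Hallgren--Zhang \cite{HZ}. The two-step degeneration was proposed
in this setting by Sun--Zhang \cite{SZ}. Our construction of it adapts
Donaldson--Sun \cite{DS} and Chen--Sun--Wang \cite{CSW}; see also
\cite{DeSz}. For algebraic germs, uniqueness of the optimal valuation is a
theorem of Han--Miao--Qi--Wang--Zhang \cite{HMQWZ}. For smooth shrinkers, a
Matsushima theorem and K-polystability are due to Esparza--Zhang \cite{EZ}.
We prove the analytic and singular versions that we need, using the basis
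type divisors of Fujita--Odaka \cite{FO} and Berndtsson's convexity
\cite{Ber}.

Section~\ref{sec:germs} lists the germs. Section~\ref{sec:rings} contains
the algebra, and Section~\ref{sec:shrinkers} verifies its hypotheses for
singular shrinkers. Section~\ref{sec:flows} identifies the tangent flows and
proves both theorems.

\section{Geometry of the contraction near a fibre}\label{sec:germs}

A \emph{Fano germ} is a proper holomorphic surjection $\Phi:M\to B\ni y$
with connected fibres, from an $n$-dimensional manifold onto a normal Stein
space, such that $-K_M$ is relatively ample. We shrink $B$ freely and write
$F$ for the reduced fibre over $y$. The contraction of \eqref{eq:krf} is a
Fano germ over each point of $Y$. For the relative vanishing, cone and
contraction theorems in the analytic category, see \cite{Fujino}. The first
proposition is a local form of Ando's theorem \cite{Ando}.

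\begin{proposition}\label{prop:curves}
A Fano germ with $\dim F\le1$ is isomorphic to the germ over the origin of
one of the following:
\begin{enumerate}[label=\textup{(\alph*)}]
\item the toric manifolds $\C^n$, $\Bl_0\C^2\times\C^{n-2}$,
 $\PP^1\times\C^{n-1}$, $\Bl_p(\PP^1\times\C)\times\C^{n-2}$;
\item $Q_4\times\C^{n-4}$;
\item $\{x_0^2+z_1x_1^2+z_2x_2^2+b(z)x_1x_2=0\}\subset\PP^2\times\C^{n-1}$,
 where $b=O(|z|^2)$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $F$ is a point, $\Phi$ is an isomorphism. Let $\dim F=1$. Then
$R^2\Phi_*$ vanishes on coherent sheaves and $R^1\Phi_*\OO_M=0$, so
$H^1(\OO_F)=0$. Thus $F$ is a simply connected union of smooth rational
curves, and line bundles near $F$ are determined by their degrees on its
components.

\step{The bimeromorphic case.}
Here $R^1\Phi_*K_M=0$, so $H^1(K_M\otimes\OO_M/I_F^j)=0$ for $j=1,2$. For
$j=1$ this gives $1+K_M\cdot F=0$, so $F$ is irreducible. For $j=2$ it gives
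$H^1(N_F^*(-1))=0$. As $\deg N_F=-1$, we get $N_F=\OO(-1)\oplus\OO^{n-2}$.
The deformations of $F$ fill a smooth divisor, and the Fujiki--Nakano
criterion identifies $\Phi$ with $\Bl_0\C^2\times\C^{n-2}\to\C^n$.

\step{Smoothness of the base.}
Otherwise all fibres are curves and the general one is $\PP^1$. A small
hypersurface transverse to $F$ at a smooth point is a closed divisor, finite
and surjective over $B$. By comparing degrees, $-K_M$ is linearly equivalent
to a disjoint union of such hypersurfaces, of total degree two over $B$. If
there are two of them, each is isomorphic to $B$. If there is one, $H$, then
$B$ is the quotient of $H$ by an involution. Were this not a reflection,
$H\to B$ would be \'etale in codimension one. By purity, its normalized
pullback would be a connected \'etale double cover of each neighbourhood of
$F$, which is impossible. So $B$ is smooth.

\step{The equation.}
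Two disjoint members of $|-K_M|$ define a double cover $M\to\PP^1\times B$.
Hence $M=\{x_0^2+q_z(x_1,x_2)=0\}$ for a family of binary quadrics $q_z$. If
$q_0$ has rank two, $M$ is a product. If it has rank one, we may take
$q_z=x_1^2+h(z)x_2^2$. Smoothness of $M$ gives $dh\ne0$, which is the last
case of (a). If $q_0=0$, smoothness says that the image of $d_0q$ has no
base point. This image is then the space of all quadrics or, in suitable
coordinates, $\langle x_1^2,x_2^2\rangle$. These are (b) and (c).
\end{proof}

The next result parallels the study of Fano conic bundles by Mori--Mukai
\cite{MM}.

\begin{proposition}\label{prop:threefolds}
A Fano germ with $n=3$ and $\dim B=\dim F=2$ is the germ over $0\in\C^2$ of
$\PP^1\times\Bl_0\C^2$, or of its blow-up along $\{0\}\times\Gamma$, where
$\Gamma$ is the exceptional curve. In particular it is toric.
\end{proposition}

\begin{proof}
We use the following consequence of the description of the nef cone of a
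Hirzebruch surface. Suppose that a nef rational curve on a geometrically
ruled surface has anticanonical degree at most two, or degree one for some
ample divisor. Then it is a fibre, or else the surface is $\PP^1\times\PP^1$
and the curve is a fibre of the other ruling.

\step{The surfaces in the fibre.}
Let $E\subset F$ be a prime divisor. Its intersection with a general ample
divisor is an exceptional curve over $B$, so $E$ is not nef. An extremal ray
negative on $E$ contracts $E$, because Proposition~\ref{prop:curves}
excludes small contractions. If the image is a point, all curves in $E$ are
numerically proportional and $E$-negative. If it is a curve, $E$ is
geometrically ruled and has degree $-1$ on the fibres.

A very general point of $E$ lies on a limit $C\subset F$ of general fibres.
This cycle has rational components and $-K_M\cdot C=2$. Also $D\cdot C=0$
for each vertical divisor $D$, that is, each divisor not dominating $B$. If
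the support of $C$ is irreducible, then $E\cdot C=0$, so $E$ is ruled and
$-K_E\cdot C=2$. Hence $E=\PP^1\times\PP^1$ and $C$ is a fibre of the second
ruling.

Otherwise $C=l+l'$, with both curves of anticanonical degree one and $l$
through the chosen point. Either $E$ is contracted to a point, or $l$ is a
fibre of a ruling and $E\cdot l=-1$. In both cases $E\cdot l'>0$. The curve
$l'$ deforms in a family of dimension at least $-K_M\cdot l'=1$. All
deformations meet $E$, so they sweep out a prime divisor $E'\subset F$.
Replace $l'$ by a general one. The same alternative holds for $(E',l')$, so
$E'\cdot l'<0$ and $E'\ne E$.

Any other vertical prime divisor is nonnegative on $l$ and $l'$, hence zero
on the plane $\Pi$ spanned by their classes. Some such divisor meets
$E\cup E'$, since the preimage of a curve through $y$ is connected. So the
curves of $E\cup E'$ do not all lie in $\Pi$. If $E$ were contracted to a
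point, a curve in $E\cap E'$ would be proportional to $l$. Then $E'$ would
be ruled with this curve horizontal, and all curves of $E\cup E'$ would lie
in $\Pi$. Thus both surfaces are ruled, and $E\cdot l'=E'\cdot l=1$. If a
component of $E\cap E'$ were a fibre of $E$, all curves of $E'$ would lie in
$\Pi$. So would all curves of $E$, as $E\cap E'$ contains a section of $E$.
By symmetry, $E$ and $E'$ meet transversely along a single common section.

\step{The conic bundle.}
In each case $E$, or $E\cup E'$, is fibred over a smooth curve $\Gamma$ by
smooth or nodal conics with trivial normal bundle. Their deformations fibre
a neighbourhood of the two-dimensional part of $F$ over a smooth surface
$S$, and $\Phi$ factors through $S$. Since $F$ is connected, it is the
preimage of a connected union of such curves $\Gamma$, with negative
definite intersection matrix. In the first case $\Gamma^2=-1$, as one sees
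on the first ruling. In the second,
\[
 0>\Gamma^2=\deg N_{E\cap E'}=-K_M\cdot(E\cap E')+2g(\Gamma)-2,
\]
so again $\Gamma$ is a $(-1)$-curve, and $-K_M\cdot(E\cap E')=1$. Two
$(-1)$-curves cannot meet in a negative definite configuration. Hence
$S\to B$ is the blow-up of a smooth point.

In the second case the squares of $E\cap E'$ in $E$ and $E'$ add up to $-1$,
so we may assume that this curve is nef in $E$. Then $E=\PP^1\times\PP^1$
and the curve is a fibre of the second ruling. Contract $E'$ along $l'$. In
both cases we now have a $\PP^1$-bundle over $S$ which is trivial over
$\Gamma$. It is trivial near $\Gamma$, because $H^1(\Gamma,\OO(j))=0$ for
$j\ge0$.
\end{proof}

A \emph{model} is one of the toric manifolds in these two propositions, or
$Q_3\times\C^{n-3}$, or $Q_4\times\C^{n-4}$. The model of the germ (c) is
$Q_3\times\C^{n-3}$. We say that a germ is of \emph{class~1} if
$\dim F\le1$, and of \emph{class~2} if $n=3$ and $\dim B=2$.

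\section{Semistable degenerations of anticanonical rings}\label{sec:rings}

\subsection{Semistable rings}

A \emph{polarized ring} is a finitely generated normal Gorenstein domain
$A=\bigoplus A_{m,a}$ of dimension $n+1$, graded by a \emph{degree}
$m\in\N$ and a \emph{weight} $a\in\R$. We require that $A_{0,0}=\C$, that
$A_{0,a}=0$ for $a<0$, and that the canonical module have a generator
$\Omega$ of bidegree $(1,0)$. The grading $a+Nm$ is positive for large $N$.

The basic example is $A(Z)=\bigoplus_mH^0(Z,-mK_Z)$, where $Z$ is a
\emph{polarized Fano fibration} \cite{SZ}. This means that $Z$ is klt and
projective with connected fibres over a normal affine variety $W$, that
$-K_Z$ is relatively ample, and that $Z$ carries a vector field $\xi$ which
generates a torus and has positive weights on the nonconstant homogeneous
functions. The weight is the eigenvalue of $\mathcal L_\xi$. Indeed, the
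total space of $K_Z$, formed locally on index one covers, is klt, carries
the tautological volume form, and maps crepantly onto $\Spec A(Z)$. It also
follows that if $\sigma_j$ has degree $m_j$ and $\sum c_jm_j<1$, then
$\sum c_j\dv\sigma_j$ is klt on $\Spec A(Z)$ exactly when it is klt on $Z$.

For fixed $m\ge1$, list the weights of $A_m$ with multiplicity as
$ma_1\le ma_2\le\cdots$, and put $p_j=e^{-a_j}/\sum_ke^{-a_k}$. Multiplying
by the first $m$ powers of a fixed element of positive degree, and using the
growth of the Hilbert function, we get
\begin{equation}\label{eq:count}
 a_j\ge-N,\qquad \#\{j:a_j\le\Lambda\}\le Cm^n(1+\Lambda)^{n+1}
 \quad(\Lambda\ge0).
\end{equation}
We call $A$ \emph{semistable} if the following hold.
\begin{enumerate}
\item[(B)] As $m\to\infty$, the sum $m^{-n}\sum e^{-a_j}$ has a positive
limit and $\sum p_ja_j\to0$.
\item[(S)] Given $\Lambda>0$ and $\eps\in(0,1)$, for all large $m$ and every
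homogeneous basis $(\sigma_j)$ of $A_m$, the divisor
$\frac{1-\eps}{m}\sum_{a_j\le\Lambda}p_j\dv\sigma_j$ on $\Spec A$ is klt.
\end{enumerate}
By (B) and \eqref{eq:count}, the tails $\sum_{a_j>\Lambda}p_j(1+a_j)$ tend
to zero as $\Lambda\to\infty$, uniformly for large $m$. We use this without
comment.

A polarized ring $A$ is a \emph{limit} of a bigraded algebra $A'$ if there
are bigraded linear isomorphisms $\iota_i:A\to A'$ with
$\iota_i^{-1}(\iota_i\sigma\cdot\iota_i\sigma')\to\sigma\sigma'$ for all
$\sigma,\sigma'$. Let $V$ be a finite sum of pieces $A_{m,a}$ generating
$A$. The same pieces generate $A'$: in any given bidegree, take $i$ large.
Let $\GG$ be the group of bigraded automorphisms of $V$. In the projective
multigraded Hilbert scheme of $\operatorname{Sym}V$ \cite{HS}, the point
$[A]$ then lies in the closure of $\GG\cdot[A']$.

\begin{lemma}\label{lem:semistable}
Let $A$ be semistable.
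\begin{enumerate}[label=\textup{(\roman*)}]
\item If a torus acts on $A$ preserving the bigrading, with characters
$m\chi_j$ on $A_m$, then $\sum p_j\chi_j$ tends to the character
$\chi(\Omega)$ of $\Omega$.
\item Every nonzero weight of $A_0$ is at least $1$.
\item The function $(m,a)\mapsto\dim A_{m,a}$ belongs to a countable set
independent of $A$.
\item If $A$ is a limit of $A'$, then $A'$ is a semistable polarized ring.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Enlarge the torus so that it induces both gradings. A cocharacter $\eta$
giving a positive grading defines a divisorial valuation with log
discrepancy $\langle\eta,\chi(\Omega)\rangle$. By (S), any limit point
$\beta$ of $\sum p_j\chi_j$ satisfies
$\langle\eta,\beta-\chi(\Omega)\rangle\le0$ on the open cone of positive
gradings. By (B), equality holds at the interior point $a+Nm$. Hence
$\beta=\chi(\Omega)$.

(ii) Let $h\in A_{0,c}$ be nonzero, with $c>0$, and take a basis adapted to
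the subspaces $h^kA_m$. Then $\frac1m\sum p_j\dv\sigma_j$ contains $\dv h$
with coefficient $\frac1m\sum_{k\ge1}e^{-kc/m}\to1/c$. So (S) gives
$c\ge1$.

(iii) Consider the torus generated by the bigrading. Its multigraded Hilbert
series is a rational function over $\mathbb Q$, so there are countably many.
This series determines $\chi(\Omega)$ and the Duistermaat--Heckman measure
$\mu=\lim m^{-n}\sum\delta_{\chi_j}$, whose support spans the affine
hyperplane of degree one. By (i), the weight is a critical point of the
strictly convex function $\eta\mapsto\int e^{-\langle\eta,\chi\rangle}d\mu$
on $\{\langle\eta,\chi(\Omega)\rangle=0\}$. So it is determined too.

(iv) Normality and the Gorenstein property are open in flat families, and
the Hilbert series determines the bidegree of $\Omega$. Property (B) is
clear. Fix $m,\Lambda,\eps$. Call a tuple of full flags in the pieces of
degree $m$ and weight at most $m\Lambda$ \emph{bad} if no compatible basis
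gives a klt divisor in (S). If some basis fails (S) along a valuation $w$,
then flags refining the filtration by $w$ are bad. The klt property is open
in our families, by inversion of adjunction \cite[Theorem~5.50]{KM} at the
vertex. So a limit of bad flags is bad, and bad flags for $A'$ would give
bad flags for $A$.
\end{proof}

The last argument and Borel's fixed point theorem also show that it suffices
to check (S) on bases of eigenvectors of any torus preserving the
bigrading.

\subsection{Uniqueness of the optimal valuation}

For a Fano germ, let $R_m$ be the space of germs along $F$ of sections of
$-mK_M$, and let $R=\bigoplus R_m$. A \emph{valuation} on $R$ is a
collection of functions $\lambda:R_m\to\R\cup\{\infty\}$ which is additive
on products, satisfies
$\lambda(\sigma+\sigma')\ge\min\{\lambda(\sigma),\lambda(\sigma')\}$,
vanishes on $\C^*$, and is positive on the maximal ideal of $R_0$. It is
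\emph{optimal} if $\gr_\lambda R$ is a semistable polarized ring.

\begin{proposition}\label{prop:unique}
A Fano germ has at most one optimal valuation.
\end{proposition}

\begin{proof}
\emph{Comparison with the graded ring.}
Let $\lambda$ be optimal, and let $\mathcal C$ be the germ at the vertex of
the analytic cone defined by $R$. It is normal of dimension $n+1$. For large
$N$, the completion of $R$ with respect to $\lambda+Nm$ is a quotient of the
domain $\widehat\OO_{\mathcal C}$. It has dimension $n+1$, so the two rings
agree. Hence lifts of generators of $\gr_\lambda R$ embed $\mathcal C$ in
some $\C^r$, and $\gr_\lambda R$ is defined by the weighted initial ideal.
In particular $\lambda+Nm$ is comparable to the order of vanishing at the
vertex.

Let $D=\sum c_j\dv\sigma_j$ be a finite sum with $c_j\ge0$ and
$\sigma_j\in R_{m_j}$. Approximate $a+Nm$ by a rational grading $\eta$ of
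$\gr_\lambda R$, without changing the initial forms of the $\sigma_j$ or of
finitely many equations generating the initial ideal. Scaling by $\eta$
degenerates $\mathcal C$ flatly to $\Spec\gr_\lambda R$. By inversion of
adjunction, $D$ is klt if its initial divisor is. The exceptional divisor of
the $\eta$-weighted blow-up defines a valuation of log discrepancy
$\eta(\Omega)$. Letting $\eta\to a+Nm$, we obtain
\begin{equation}\label{eq:disc}
 D\text{ klt}\quad\Longrightarrow\quad
 \sum c_j\bigl(\lambda(\sigma_j)+Nm_j\bigr)\le N .
\end{equation}

\step{An entropy inequality.}
Let $\lambda'$ be optimal as well. Choose $\sigma_j\in R_m$ inducing bases
of both graded spaces, with values $ma_j$ and $ma_j'$ and probabilities
$p_j$ and $p_j'$. The numbers $1+|a_j|$ and $1+|a'_j|$ are comparable. Apply
(S) for $\lambda$, and then \eqref{eq:disc} for $\lambda'$. This gives
$\limsup\sum p_ja_j'\le0$. By symmetry and (B),
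\[
 \sum(p_j-p_j')\log(p_j/p_j')=\sum(p_j-p_j')(a_j'-a_j)\le o(1).
\]
Pinsker's inequality yields $\sum|p_j-p_j'|\to0$. Thus $a_j-a_j'$ tends to a
constant in probability, and (B) shows that the constant is zero. Hence, for
all $\Lambda,\eps>0$,
\begin{equation}\label{eq:most}
 \#\{j:a_j\le\Lambda,\ |a_j-a_j'|>\eps\}=o(m^n).
\end{equation}

Suppose that $\lambda'(\sigma)-\lambda(\sigma)=3\eps>0$ for some
$\sigma\in R_k$. By (B) and \eqref{eq:most}, there are $a$ and $c>0$ such
that, for infinitely many $m$, at least $cm^n$ indices have $a_j<a+\eps$ and
$a_j'\ge a-\eps$. Multiply the span of these $\sigma_j$ by $\sigma^m$. On
the resulting subspace of $R_{(k+1)m}$, every nonzero element has
$\lambda<\gamma$ and $\lambda'\ge\gamma+m\eps$, where
$\gamma=m(\lambda(\sigma)+a+\eps)$. This contradicts \eqref{eq:most} in
degree $(k+1)m$. So $\lambda'\le\lambda$, and symmetry gives equality.
\end{proof}

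\subsection{Rigidity of the models}

Let $A$ be the algebraic anticanonical ring of a model. We fix a connected
reductive group $G$ acting on $A$, generated by the degree scaling and by
automorphisms of the model. For toric models, $G$ is the big torus. For
$Q_3\times\C^{n-3}$, it is the diagonal torus preserving the equation up to
a scalar. For $Q_4\times\C^{n-4}$, it is generated by the natural action of
$SL_2$ on $(x_1,x_2)$ and $(z_1,z_2,z_3)$, and by the diagonal torus which
preserves the equation up to a scalar and commutes with $SL_2$. A real
grading is \emph{central} if it comes from the centre of $G$.

\begin{lemma}\label{lem:rigid}
Let $w$ be a $G$-invariant valuation on $A$. Suppose that $\gr_wA$ is a
semistable polarized ring, its weight being induced by $w$ or by a central
grading. Then $w$ is given by a central grading. In particular
$\gr_wA\cong A$.
\end{lemma}

\begin{proof}
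In the toric case the weight spaces of $G$ are lines, and the claim is
clear.

\step{The model $Q_3$.}
Here $A=\C[x,z]/(x_0^2+z_1x_1^2+z_2x_2^2)$. The $G$-invariant rational
functions form the function field of the line
$\{[x_0^2:z_1x_1^2:z_2x_2^2]\}\subset\PP^2$. If $w$ is trivial on this
field, it is constant on each weight space, hence a grading. Otherwise it is
centred at a point of the line, where at least two of the three coordinates
are nonzero. The corresponding two monomials have proportional initial
forms. By normality, $\gr_wA$ then contains a square root of $z_1$, $z_2$ or
$z_1z_2$. The character of such a root does not occur in $A$, a
contradiction. Note that only normality was used.

\step{The model $Q_4$.}
Let $A^+$ be the ring of highest weight vectors of $SL_2$. Put
$u=z_1x_1+z_3x_2$ and $\delta=z_1z_2-z_3^2$. The classical list of
covariants of a binary quadric and a linear form gives
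\[
 A^+=\C[u,x_0,x_2,z_1,\delta,z_4,\dots,z_{n-1}]/
 (u^2+z_1x_0^2+\delta x_2^2).
\]
This is the ring of the previous step, and a maximal torus of $G$ acts
through its full diagonal torus. The ring $\gr_w(A^+)=(\gr_wA)^+$ is normal,
so $w$ is a linear function of the highest weight. Modulo central gradings,
$w=\kappa\eta$, where
\[
 \eta(z_1)=\eta(x_2)=0,\qquad \eta(u)=\eta(x_0)=1,\qquad \eta(\delta)=2,
\]
and $\eta$ vanishes on the remaining coordinates.

Suppose that $\kappa\ne0$. Then $\eta$ is a grading of $\gr_wA$, and so is
the $SL_2$-highest weight $h$. The canonical generator of $A^+$ has the
character of $z_1\delta x_0x_2/u$, with $h=2$ and $\eta=2$. Let the variable
$v$ record $h$, and let the other variables record the central gradings. The
Hilbert series of $\gr_wA$ and $A^+$ are related by $H=\partial_v(vH^+)$.
Differentiating the Gorenstein symmetry of $vH^+$ under inversion of all
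variables shows that $H$ has the symmetry with the same character as $H^+$.
Thus $\eta(\Omega)=2$.

The monomials with $u$-exponent $e\le1$ form a basis of $A^+$. On one
containing $\delta^bx_0^ix_2^ju^e$, with $i+j+e=m$, we have $\eta=2b+i+e$.
The dimension of the corresponding representation does not depend on $b$. So
the mean of $b/m$ for the probabilities $p_j$ tends to $1/a(\delta)$, where
$a(\cdot)$ is the weight. By Lemma~\ref{lem:semistable}(ii),
$a(\delta)\ge2a(z_1)\ge2$. The limit law of $i/m$ has a density on $[0,1]$,
so its mean is less than $1$. The mean of $\eta/m$ therefore tends to a
number less than $2$. This contradicts Lemma~\ref{lem:semistable}(i).
\end{proof}

The next proof is the usual slice argument, as in \cite{DS,CSW}.

\begin{proposition}\label{prop:closed}
Give the ring $A$ of a model a central weight. Let $A_\infty$ be a
semistable limit of $A$ whose group $H$ of bigraded automorphisms is
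reductive. Then $A_\infty\cong A$.
\end{proposition}

\begin{proof}
Embed the Hilbert scheme $\GG$-equivariantly in a projective space. The
stabilizer of $o=[A_\infty]$ is $H$. Hence there is an $H$-invariant affine
slice $\Sigma$ through $o$, on which $H$ acts linearly, such that the map
from $\GG\times_H\Sigma$ to the projective space is \'etale at $[1,o]$.
Within the \'etale locus, the preimage of $\GG\cdot[A]$ is a finite union of
orbits, and one of them has $[1,o]$ in its closure. So we may represent $A$
by $o'\in\Sigma$ with $o\in\overline{Ho'}$, and with $H_{o'}$ of finite
index in $\GG_{o'}$. As $G$ is connected, its image lies in $H_{o'}$. By
Kempf \cite[Corollary~4.5]{Kempf}, a one-parameter subgroup of $H$ commuting
with $G$ drives $o'$ to $o$. Thus $A_\infty$ is the graded ring of a
$G$-invariant filtration of $A$. This filtration is a valuation because
$A_\infty$ is a domain, and Lemma~\ref{lem:rigid} applies.
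\end{proof}

\subsection{Two germs with singular optimal degeneration}

Let $X'\subset\PP^3\times\PP^1$ be the total space of the pencil spanned by
the singular toric cubic $S'=\{x_0^3=x_1x_2x_3\}$ and a general cubic. It is
smooth, and $-K_{X'}=\OO(1,1)$. Consider its map to $\PP^1$.

Next let $S''=\{q=0\}\subset\PP^2\times\PP^2$, where
$q=w_1x_2x_3+w_2x_1x_3+w_3x_1x_2$. Its singularities are three nodes. Write
$z_0,e,w_1,w_2,w_3$ for the Cox coordinates of $\Bl_0\PP^3$, with
exceptional divisor $E=\{e=0\}$. For a general form $g$ of bidegree $(2,2)$,
put
\[
 X''=\{z_0\,q(x,w)+e\,g(x,w)=0\}\subset\PP^2\times\Bl_0\PP^3 .
\]
This fourfold is smooth, by Bertini's theorem and because $g\ne0$ at the
nodes. Its anticanonical bundle $\OO(1)\boxtimes\OO(2H-E)$ is ample. Its map
to $\PP^3$ has a conic as general fibre and $S''$ as the fibre over $0$.

\begin{proposition}\label{prop:examples}
Let $S$ be $S'$ or $S''$, and let $X_0$ be the total space of its normal
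bundle. The Fano germ along $S$ has an optimal valuation with graded ring
$A(X_0)$.
\end{proposition}

\begin{proof}
Put $\lambda=c(\ord_S-m)$. As $-S$ is relatively nef, vanishing gives
\[
 \gr_\lambda R=\bigoplus_{m,k\ge0}H^0\bigl(S,(-mK_M-kS)|_S\bigr)=A(X_0).
\]
The limiting mean of $k/m$ runs from $\infty$ to $0$ as $c$ runs through
$(0,\infty)$. Choose $c$ so that it equals $1$. Then (B) holds. For any
homogeneous basis, $\frac1m\sum p_j\dv\sigma_j$ is the sum of $(1+o(1))$
times the zero section and the pullback of a divisor $D$ on $S$. It suffices
to show that $(1-\eps)D$ is klt for large $m$, when the basis consists of
eigenvectors of a two-dimensional torus acting on $S$. We choose the
elements with $a_j>\Lambda$ to be monomials, so that $D$ has finite support.

For $S'$, the divisor $D$ is anticanonical, torus invariant and symmetric in
$x_1,x_2,x_3$. It is therefore the toric boundary, which is log canonical.

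For $S''$, let the torus scale each pair $(x_i,w_i)$, and put $t_i=w_i/x_i$,
so that $t_1+t_2+t_3=0$. We are dealing with sections of $\OO(m,l)$, where
$l=m+k$. Inspecting orders along the divisors $\{x_i=w_i=0\}$ and
$\{x_i=x_j=0\}$ shows that the eigenspaces are
\[
 x^\gamma\,t_1^{r_1}t_2^{r_2}t_3^{r_3}\cdot\C[t_1,t_2]_d,\qquad
 |\gamma|=m+l,\quad r_i=(\gamma_i-m)_+,\quad d=l-\textstyle\sum r_i .
\]
Denote means divided by $m$ by a bar. Then $\bar l\to2$. By symmetry,
$\bar r_i=\bar r$ and $\bar\gamma_i=(1+\bar l)/3\to1$. A basis of binary
forms of degree $d$ vanishes to mean order at most $d/2$ at any point. So
$D=\bar\gamma_1\dv(x_1x_2x_3)+\dv h$, where $h$ is a product of positive
powers of linear forms in $t$, of total degree $\bar l$, with all exponents
at most $\bar r+\bar d/2\le\bar l/2$. Up to the factor $\bar l/2$ and an
error $o(1)\dv(x_1x_2x_3)$, the divisor $D$ is therefore a convex
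combination of divisors $\dv(x_1x_2x_3L_1L_2)$ with $L_1,L_2$ independent
linear forms. Each of these is log canonical, being the polar divisor of
\[
 d\log(x_1/x_3)\wedge d\log(x_2/x_3)\wedge d\log(L_1/L_2).
\]
As $S''$ is klt, so is $(1-\eps)D$ for large $m$.
\end{proof}

\section{Application to singular K\"ahler--Ricci shrinkers}
\label{sec:shrinkers}

We write $\Delta=\tr_\omega\ddb$, $\Box=\partial_t-\Delta$,
$\Sc=\tr_\omega\Ric$ and $dV=\omega^n/((2\pi)^nn!)$. Shift time so that the
singular time is $0$, and discard the first half of the flow. Put
$s=-\log|t|$ and $\omega_s=\omega(t)/|t|$, with distance $d_s$ and balls
$B_s$. For $x\in X$, let $\nu^x$ be a subsequential limit of the conjugate
heat kernel measures $\nu_{x,t';t}$ as $t'\nearrow0$. Write
$d\nu^x_t=e^{-f_s}dV_{\omega_s}$.

\subsection{Local limits of the flow}

There is a constant $C_0$, independent of $x$, such that
\begin{gather}
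 |\Sc(\omega_s)|\le C_0,\qquad
 \|h\|_{L^{2n/(n-1)}(\omega_s)}\le C_0\|h\|_{W^{1,2}(\omega_s)},
 \label{eq:E1}\\
 \int d_{\omega(t)}(x,\cdot)\,d\nu_{x,t';t}\le C_0\sqrt{t'-t},\qquad
 d_s\le e^{(s-s')/2}d_{s'}+2C_0\quad(s'\ge s),\label{eq:E2}\\
 C_0^{-1}d_s(x,\cdot)^2-C_0\le f_s\le C_0d_s(x,\cdot)^2+C_0 .\label{eq:E3}
\end{gather}
The scalar curvature bound is \cite[Theorem~1.1]{JSI}. The Sobolev
inequality and the moment bound are in \cite[Section~2 and Lemma~4.1]{JSII}.
The distance comparison follows from the moment bound and
\cite[Lemma~2.7]{Bam1}. The lower bound in \eqref{eq:E3} follows from
\eqref{eq:E2} and \cite[Theorem~7.2]{Bam1}. For the upper bound, use the
reproduction formula at time $t/2$, then \eqref{eq:E2} and the Gaussian
lower bound \cite[Theorem~1.4]{BZ} on $[t,t/2]$.

The equation $\Box\Sc=|\Ric|^2$ bounds the spacetime integral of $|\Ric|^2$
against conjugate heat kernels. By Duhamel's formula and Cauchy--Schwarz,
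the following holds in any rescaling of the flow. If $\delta\le1$ and $w$
vanishes at time $-1-\delta$, then on $[-1-\delta,-1]$
\begin{equation}\label{eq:E4}
 \Box w\le A_1|\Ric|+A_2\quad\Longrightarrow\quad
 w\le C\sqrt\delta\,A_1+\delta A_2\qquad(A_1,A_2\ge0).
\end{equation}

Suppose that $s_i\to\infty$ and that the oscillation of the Nash entropy of
$\nu^{x_i}$ on $[s_i-L,s_i+L]$ tends to zero for every $L$. By Bamler
\cite{Bam2,Bam3}, in the form \cite[Theorem~3.1]{JSI}, the rescaled flows
subconverge to a singular shrinker $(Z,\omega,f)$. We call it a \emph{limit
shrinker}. On its regular part $Z^\circ$, the measure $d\nu=e^{-f}dV$ has
mass one, the field $\xi=\nabla^{1,0}f$ is holomorphic, and
\begin{equation}\label{eq:soliton}
 \Ric+\ddb f=\omega,\qquad |\partial f|^2=f-\bar f+n-\Sc,\qquad
 \bar f=\int f\,d\nu .
\end{equation}
The function $f$ is proper on $Z$, and $\bar f-n$ is the entropy. There are
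cutoffs vanishing near the singular set which tend to $1$ and whose
gradients tend to zero in $L^3_{\rm loc}$. With cutoffs in $f$, they justify
our integrations by parts, and they extend \eqref{eq:E1} across the singular
set.

By Hallgren--Zhang \cite[Theorems~A--C]{HZ}, $(Z,\xi)$ is a simply connected
polarized Fano fibration $\pi:Z\to W$, its smooth locus is $Z^\circ$, and
$\omega$ has locally bounded potentials. Let $\TT$ be the compact torus
generated by $\operatorname{Im}\xi$, and let $\varphi_s$ be the flow of
$\operatorname{Re}\xi$. The limit flow is $\omega_s=\varphi_s^*\omega$,
$f_s=f\circ\varphi_s$. Since the potentials are bounded, local sections of
$-mK_Z$ have locally bounded norm, and local generators have norm bounded
below. For $\sigma\in A(Z)_{m,a}$,
\begin{equation}\label{eq:growth}
 \xi\log|\sigma|^2=a+m\Delta f .
\end{equation}
The right side and $\dv\xi=\Delta f$ are bounded, while $f$ grows
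exponentially along $\varphi_s$ outside a compact set. Hence $|\sigma|$
grows at most polynomially in $f$. If $\sigma\ne0$, then $\log|\sigma|$ lies
in every $L^p(\nu)$, $p<\infty$; locally this holds because $Z$ is klt.

An \emph{admissible flow} is a smooth local limit $(M,\omega(t),x,\nu_t)$,
$t_0<t<0$, of parabolic rescalings of $(X,\omega(t),x_i,\nu^{x_i})$ by
factors at least one, with two additional data.
\begin{itemize}
\item A proper holomorphic map $P$ from $M$ to a unit ball, with $P(x)=0$,
with $P^{-1}(0)$ connected, and with $|\partial P|_{\omega(t)}$ bounded on
$M\times(t_0,0)$.
\item A function $U$ with $\ddb U=\omega-|t|\Ric$ and
$\partial_tU=n-|t|\Sc$. Thus $\Box U=0$.
\end{itemize}
The Stein factorization of $P$ is then a Fano germ. By
\cite[Proposition~2.1 and Lemma~4.1]{JSI}, the original flow is admissible
near each fibre of $\Phi$. For fixed $r$, the balls $B_s(x,r)$ enter every
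neighbourhood of $P^{-1}(0)$ as $s\to\infty$. So \eqref{eq:E3} and the
distance comparison hold on these balls, $f_s\ge C_0^{-1}r^2-C_0$ outside
them, and \eqref{eq:E1} and \eqref{eq:E4} hold for compactly supported
functions.

Let $M_i$ be admissible flows with chosen times $s_i$, and rescale so that
$s_i$ becomes $0$. We write $(M_i,s_i)\to Z$ if the rescaled lifetimes tend
to infinity, $\sup|\partial P_i|\to0$, and the complex structures, metrics
and functions $f_s$ converge smoothly on compact subsets of
$Z^\circ\times\R$, under embeddings $\psi_i$ of an exhaustion of $Z^\circ$.
For a fixed $M$ we call $Z$ a \emph{tangent flow}. Every sequence
$s_i\to\infty$ has a subsequence with a tangent flow. Indeed, we may assume
that the entropies of the flows approximating $M$ converge to a bounded
monotone function of $s$. This function has a limit at infinity, so a
diagonal sequence in $X$ produces a limit shrinker.

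Since $\nu(Z^\circ)=1$, the bound \eqref{eq:E3} gives the following. For any
$r$ and $\eps$ there is a compact $L\subset Z^\circ$ with
\begin{equation}\label{eq:dense}
 \Vol\bigl(B_{s_i}(x_i,r)\setminus\psi_i(L)\bigr)<\eps
 \quad\text{for large }i .
\end{equation}

\subsection{Approximation of sections}

\begin{lemma}\label{lem:approx}
Let $(M_i,s_i)\to Z$. There are $r_i\to\infty$ and open sets $O_i$
containing $B_{s_i}(x_i,r_i)\cup P_i^{-1}(0)$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item On $O_i$ we have $\omega_{s_i}-\Ric=\ddb u_i$, where the $u_i$ are
uniformly bounded on balls of fixed radius.
\item Each $\sigma\in A(Z)_m$ is the smooth limit on $Z^\circ$ of
holomorphic sections on $O_i$ which are uniformly bounded on balls of fixed
radius. Moreover $|\nabla\sigma|\le Ce^{Cf}$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{A gauge.}
A resolution of $Z$ has first Betti number zero, since $Z$ is simply
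connected with rational singularities. The classes of its exceptional
divisors are independent by the negativity lemma. Hence $H^1(Z^\circ;\R)=0$.
Exhaust $Z^\circ$ by compact domains onto which it deformation retracts.
Work at time $-1$, suppress $\psi_i$, and put
$d^c=\frac{\sqrt{-1}}2(\bar\partial-\partial)$. Since $dd^c(U_i-f)\to0$,
there are real functions $v_i$ with $d^c(U_i-f)-dv_i\to0$ locally smoothly.
Then $E_i=\exp(\frac12(U_i-f)+\sqrt{-1}v_i)$ satisfies
\[
 |E_i|^2e^{-U_i}=e^{-f},\qquad E_i^{-1}\bar\partial E_i\to0 .
\]
The manifold $M_i$ is weakly pseudoconvex, and the metric
$e^{-U_i}\omega^n$ on $-K_{M_i}$ has curvature $\omega$. So H\"ormander's
estimate \cite[Chapter~VIII, \S6]{Dem} holds for sections of $-mK_{M_i}$
with the norm $\int|\cdot|^2e^{-(m+1)U_i}dV$. Apply it to cutoffs of
$E_i^{m+1}\sigma$. We get global holomorphic sections $\tilde\sigma_i$ of
bounded norm with $\tilde\sigma_i/E_i^{m+1}\to\sigma$ on $Z^\circ$.

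\step{A gradient estimate.}
Put $G=|\tilde\sigma_i|^2_{\omega(t)}e^{-(m+1)U_i}$ for $t\in[-2,-1]$. Since
$\Delta G\ge-CG$ and $|\partial_tG|\le CG$, Moser iteration gives $G\le C$
on $\{|P_i|\le3/4\}$. Away from the zeros, $h=\log G$ satisfies $\Box h=0$
and $|\partial\bar\partial h|\le C(1+|\Ric|)$. Let $Q=G|\partial h|^2$,
which is smooth, and $H=G(|h_{kl}+h_kh_l|^2+|h_{k\bar l}|^2)$. The Bochner
formula gives
\[
 \begin{gathered}
 \Box G=-Q,\qquad |\partial G|^2=GQ,\qquad |\partial Q|^2\le2QH,\\
 \Box Q=-H-2Gh_{k\bar l}h_{\bar k}h_l\le-H+C(1+|\Ric|)Q .
 \end{gathered}
\]
Take cutoffs $\eta,\eta_1$ in $|P_i|^2$ and $t$, supported in
$\{|P_i|<3/4,\ t>-1-\delta\}$. Choose them with $\eta_1=1$ on the support of
$\eta$, and $\eta=1$ on $\{|P_i|\le1/2,\ t=-1\}$. For a large constant
$C_\delta$, the function $w=\eta^2Q+C_\delta\eta_1^2G$ satisfies
$\Box w\le C|\Ric|\sup w+C'_\delta$, with $C$ independent of $\delta$. For
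small $\delta$, \eqref{eq:E4} bounds $w$. So $Q\le C$ on $\{|P_i|\le1/2\}$
at time $-1$. In the limit this gives the bound on $\nabla\sigma$.

\step{Removal of the gauge.}
Let $F_i$ be the function obtained from $\sigma=1$. The functions
$|F_i|^2e^{-U_i}$ are uniformly Lipschitz and converge to $e^{-f}$ on
$Z^\circ$. By \eqref{eq:dense} and noncollapsing, $\psi_i(L)$ is as dense as
we wish in a given ball, where $f_{s_i}$ is bounded by \eqref{eq:E3}. So
these functions are bounded below on balls of fixed radius. Also $F_i$ is
constant on $P_i^{-1}(0)$. Take $O_i=\{F_i\ne0\}$,
$u_i=U_i-\log|F_i|^2$, and the sections $\tilde\sigma_i/F_i^{m+1}$.
\end{proof}

\subsection{Semistability and reductivity}

Fix a limit shrinker $Z$ and a $\TT$-invariant affine open set
$Z'\subset Z^\circ$. Holomorphic $L^2$ sections on $Z'$ extend to $Z$.
Holomorphic eigensections of $\TT$ are algebraic, and $\TT$-invariant
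holomorphic functions are constant.

\begin{proposition}\label{prop:semistable}
The ring $A(Z)$ is semistable, and $m^{-n}\sum e^{-a_j}\to e^{\bar f}$.
\end{proposition}

\begin{proof}
\emph{Bergman densities.}
Let $(e_j)$ be a homogeneous basis of $A(Z)_m$, orthonormal for
$\int|\cdot|^2e^{-(m+1)f}dV$. Put $b_j=|e_j|^2e^{-(m+1)f}$ and
$\rho_m=\sum b_j$. The pointwise squared norm $b$ of any holomorphic section
satisfies $\Delta b\ge-Cmb$, so Moser iteration gives $\rho_m\le Cm^n$.
Tian's peak sections \cite{Tian}, constructed on $Z'$, give
$m^{-n}\rho_m\to1$ almost everywhere.

Put $g_j=f-\bar f-ma_j/(m+1)$. By \eqref{eq:soliton} and \eqref{eq:growth},
$\dv(b_j\xi)=-(m+1)g_jb_j$. Induction on $k$ yields
\begin{equation}\label{eq:moments}
 \int g_j^{2k}b_j\,dV=\frac{2k-1}{m+1}\int g_j^{2k-2}|\partial f|^2b_j\,dV
 \le C_k\Bigl(\frac{1+|a_j|}m\Bigr)^k .
\end{equation}
With \eqref{eq:count} and dominated convergence, this shows that
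$m^{-n}\sum\delta_{a_j}$ tends to $(f-\bar f)_*dV$. Property (B) and the
stated limit follow. Now set
\[
 \gamma_j=\int b_j\,(1+e^f\rho_m)^{-1-1/m}\,dV .
\]
We have $(1+e^f\rho_m)^{-1-1/m}\ge m^{-n}e^{-f}(1-\eps_m)$, where
$0\le\eps_m\le1$ and $\eps_m\to0$ almost everywhere. The total error is at
most $C\int\eps_m\,d\nu\to0$. By \eqref{eq:moments},
$\int b_je^{-f}dV=e^{-\bar f-a_j}+o(1)$ for $a_j\le\Lambda$. Therefore,
uniformly in the basis,
\begin{equation}\label{eq:balanced}
 \sum_{a_j\le\Lambda}(p_j-\gamma_j)_+\longrightarrow0 .
\end{equation}

\step{Convexity.}
Let $w$ be the order along a prime divisor over $Z$, with log discrepancy
$\alpha$. Choose $(e_j)$ compatible with $w$ in each weight space, and put
$w_j=w(e_j)\ge0$. Consider the $\TT$-invariant measures
\[
 \nu^\tau=\Bigl(1+e^f\sum_{a_j\le\Lambda}e^{\tau w_j}b_j\Bigr)^{-1/m}\nu,
 \qquad \mathcal F(\tau)=-\log\nu^\tau(Z).
\]
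With $\tau=\operatorname{Re}\zeta$, they form a semipositive metric on
$-K_{Z'}$ over $Z'\times\C$. The optimal $L^2$ extension theorem \cite{GZ}
extends the function $1$ from the fibre over the centre $\zeta_0$ of any
disc, with mean squared norm at most $e^{-\mathcal F(\zeta_0)}$. After
averaging over $\TT$, the extension depends only on $\zeta$. Jensen's
inequality then gives the submean inequality, so $\mathcal F$ is convex;
compare \cite{Ber}.

Let $z$ be a local equation of the divisor at a general point. On
$\{|z|^2\le e^{-\tau}\}$ the bracket is bounded, and this set has
$\nu$-measure at least $ce^{-\alpha\tau}$. So
$\mathcal F(\tau)\le\alpha\tau+C$ for $\tau\ge0$, and
$\mathcal F'(0)\le\alpha$. As $\nu^0(Z)\le1$, we obtain
$\frac1m\sum_{a_j\le\Lambda}\gamma_jw_j\le\alpha$.

For $a_j\le\Lambda$, the element $e_j$ vanishes to order at most
$C_\Lambda m$ at the vertex of $\Spec A(Z)$. The Izumi inequality
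\cite[Theorem~3.1]{Li} bounds its log canonical threshold below by
$c_\Lambda/m$. Hence $w_j\le C'_\Lambda m\alpha$. With \eqref{eq:balanced},
we get
\[
 \frac1m\sum_{a_j\le\Lambda}p_jw_j\le(1+o(1))\alpha,
\]
uniformly in $w$. A compatible basis maximizes the left side among all
homogeneous bases, so (S) follows.
\end{proof}

\begin{proposition}\label{prop:reductive}
The group of bigraded automorphisms of $A(Z)$ is reductive.
\end{proposition}

\begin{proof}
Up to a multiple of the degree, a bigraded derivation is $\mathcal L_V$ for
an algebraic vector field $V$ commuting with $\xi$. We show that the Lie
algebra of these derivations is closed under taking adjoints. Put
$L=\Delta-\operatorname{Re}\xi$.

\step{Integrability of $V$.}
Choose homogeneous $\sigma_0,\dots,\sigma_n$ of one degree with
$y_k=\sigma_k/\sigma_0$ algebraically independent. The functions $Vy_k$ and
the form $dy_1\wedge\dots\wedge dy_n$ are quotients of homogeneous elements
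of $A(Z)$. Cramer's rule bounds $|V|$ in terms of these and the $|dy_k|$. By
Lemma~\ref{lem:approx}(ii) and the remarks after \eqref{eq:growth}, the
function $h=\log(1+|V|^2)$ lies in every $L^p(\nu)$, $p<\infty$.

From $L|V|^2=|\nabla V|^2-|V|^2$ we get $Lh\ge-1$. The cutoffs show that
$h\in W^{1,2}(\nu)$, and Moser iteration shows that $h$ is locally bounded
on $Z$. Let $w=e^{p\min\{h,N\}}$. Testing with $w^2$ gives
$\int|\partial w|^2d\nu\le p\int w^2d\nu$. Also
\[
 \int(f-\bar f)w^2\,d\nu=\int\operatorname{Re}\xi(w^2)\,d\nu
 \le\frac12\int|\partial f|^2w^2\,d\nu+2\int|\partial w|^2\,d\nu .
\]
So $\int fw^2d\nu\le C_p\int w^2d\nu$, and half of the mass of $w^2$ lies in
a compact set independent of $N$. Letting $N\to\infty$, we conclude that
$|V|\in L^p(\nu)$ for all $p<\infty$.

\step{The potential.}
Let $\theta=Vf-\dv V$. By \eqref{eq:soliton}, $V=\nabla^{1,0}\theta$. The
function $\theta$ is $\TT$-invariant, so $L\theta=-\theta$. It is locally
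bounded, because $m(\dv V)\sigma=\nabla_V\sigma-\mathcal L_V\sigma$ and
$-mK_Z$ is globally generated for some $m$. The identity
$\int\eta^2|\theta|^2d\nu=\int V(\eta^2\bar\theta)\,d\nu$ for cutoffs $\eta$
gives $\theta\in L^2(\nu)$. If $\vartheta$ is the real or imaginary part of
$\theta$, it follows that
\[
 \int\vartheta\,d\nu=0,\qquad
 \int|\partial\vartheta|^2\,d\nu=\int\vartheta^2\,d\nu .
\]

\step{Equality in H\"ormander's estimate.}
Let $\psi\in C_c^\infty(Z^\circ)$ be real and $\TT$-invariant. For small
$\eps$, H\"ormander's estimate on $Z'$, averaged over $\TT$, gives
\[
 \inf_{c\in\R}\int(\vartheta-c)^2e^{-\eps\psi}\,d\nu\le
 \int|\partial\vartheta|^2_{\omega+\eps\ddb\psi}\,e^{-\eps\psi}\,d\nu .
\]
Equality holds at $\eps=0$, so the derivatives there agree. With
$Y=\nabla^{1,0}\vartheta$, this reads
$\int\psi_{j\bar k}Y^j\bar Y^k\,d\nu=\int\psi(\vartheta^2-|Y|^2)\,d\nu$. Two
integrations by parts turn the left side into
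$\int\psi(\vartheta^2-|Y|^2+|\bar\partial Y|^2)\,d\nu$. Hence $Y$ is
holomorphic. It commutes with $\xi$, so $\mathcal L_Y$ is a bigraded
derivation. The flow of $\operatorname{Im}Y$ preserves $\omega$ and $f$, so
$\mathcal L_Y$ is self-adjoint. Thus $V=Y_1+\sqrt{-1}Y_2$ for two such
fields, and the adjoint of $\mathcal L_V$ is again a derivation.
\end{proof}

\section{Tangent flows and the curvature estimate}\label{sec:flows}

\begin{proposition}\label{prop:twostep}
\begin{enumerate}[label=\textup{(\roman*)}]
\item The germ of an admissible flow has an optimal valuation $\lambda$, and
$A(Z)$ is a limit of $\gr_\lambda R$ for every tangent flow $Z$.
\item Let $Z_i$ be smooth limit shrinkers, admissible near their central
fibres, all with the same bigraded ring $A$. If $(Z_i,s_i)\to Z$, then
$A(Z)$ is a limit of $A$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Norms.}
Choose $\rho$ so large that $B_s(x,2C_0+3)\subset\{f_s<\rho-1\}$, and that
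$|\partial f|\ge1$ on $\{f\ge\rho-1\}$ in every limit shrinker. Put
$D_s=\{f_s<\rho\}$. By \eqref{eq:E2} and \eqref{eq:E3}, there is $\ell$ with
$D_{s'}\subset B_s(x,2C_0+1)$ for $s'\ge s+\ell$. For holomorphic sections
of $-mK_M$ on $D_s$, define
\[
 \|\sigma\|_s^2=\int(\rho-f_s)_+|\sigma|^2_{\omega_s}e^{-f_s}dV_{\omega_s},
 \qquad q_s(\sigma)=\frac1\ell\log\frac{\|\sigma\|_s^2}{\|\sigma\|_{s+\ell}^2}.
\]
By self-similarity of the limits, we may take all times in $\ell\N$.

On a limit shrinker, every backward orbit of $\varphi_s$ enters $D_0$ and
stays there. So a section on $D_0$ is an orthogonal sum of elements
$\sigma_a\in A(Z)_{m,a}$, and
\begin{equation}\label{eq:modes}
 \|\sigma\|_s^2=\sum_ae^{-as}\|\sigma_a\|_0^2 .
\end{equation}
Let $(M_i,s_i)\to Z$ and $\|\sigma_i\|_{s_i}\le C$. Moser iteration bounds
$\sigma_i$ on $B_{s_i}(x_i,2C_0+1)$, and \eqref{eq:E1} compares pointwise
norms at different times. By \eqref{eq:dense}, a subsequence has a limit
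$\sigma$ on $D_0$ with
\begin{equation}\label{eq:compact}
 \|\sigma\|_0\le\liminf\|\sigma_i\|_{s_i},\qquad
 \|\sigma\|_{k\ell}=\lim\|\sigma_i\|_{s_i+k\ell}\quad(k\ge1).
\end{equation}

\step{The weights are constant.}
Let $\mu_k(s)$ be the infimum of $\sup_Vq_s$ over $k$-dimensional spaces $V$
of sections. By \eqref{eq:modes}, \eqref{eq:compact} and
Lemma~\ref{lem:approx}, $\mu_k(s_i)$ tends to the $k$-th weight of $A(Z)_m$,
or to $\infty$ if there is none. In case (ii), $A(Z)$ therefore has the
weights of $A$. In case (i), $\mu_k(s_i)$ and $\mu_k(s_i+\ell)$ have the
same limit. So the set of limit points of $\mu_k$ is connected. It is
countable by Proposition~\ref{prop:semistable} and
Lemma~\ref{lem:semistable}(iii), hence a point. Thus all tangent flows have
the same weights.

\step{The valuation.}
Consider case (i), and let $\gamma$ not be a weight in degree $m$. We claim
that, for large $s$,
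\begin{equation}\label{eq:three}
 q_s(\sigma)\le\gamma\quad\Longrightarrow\quad q_{s+\ell}(\sigma)\le\gamma .
\end{equation}
Otherwise normalize $\|\sigma_i\|_{s_i+\ell}=1$ and pass to a limit. It
satisfies
$e^{-\gamma\ell}\|\sigma\|_0^2+e^{\gamma\ell}\|\sigma\|_{2\ell}^2\le
2\|\sigma\|_\ell^2=2$, contrary to \eqref{eq:modes}. For $\sigma\in R_m$ we
may therefore define
\[
 \lambda(\sigma)=\lim_{s\to\infty}q_s(\sigma)
 =-\lim_{s\to\infty}s^{-1}\log\|\sigma\|_s^2\in\R\cup\{\infty\}.
\]
If $\lambda(\sigma)$ is finite, then $\sigma/\|\sigma\|_s$ subconverges along
any sequence to a nonzero homogeneous section. As $A(Z)$ is a domain,
$\lambda$ is additive on products. Put $\mathcal F^a=\{\lambda\ge a\}$.

Approximate a basis of $\bigoplus_{a<\gamma}A(Z)_{m,a}$ by
Lemma~\ref{lem:approx}, and let $E_i$ be the span of the approximations. For
large $i$ we have $q_{s_i}\le\gamma$ on $E_i$, so
$E_i\cap\mathcal F^\gamma=0$. Conversely, let $V\subset R_m$ be
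$k$-dimensional with $V\cap\mathcal F^\gamma=0$. By \eqref{eq:three} and
compactness of $\PP(V)$, $q_s\le\gamma$ on $V$ for all large $s$. So the
$k$-th weight is less than $\gamma$. Therefore
\begin{equation}\label{eq:split}
 R_m=E_i\oplus\mathcal F^\gamma R_m\quad\text{for large }i .
\end{equation}
In particular $\{\lambda>0\}\subset R_0$ is the maximal ideal. In case (ii),
\eqref{eq:three} holds on each $Z_i$ by \eqref{eq:modes}, the graded ring is
$A$, and \eqref{eq:split} follows in the same way.

\step{The products.}
By \eqref{eq:three}, a sequence in $\mathcal F^\gamma$ that is bounded for
$\|\cdot\|_{s_i}$ has only limits with all weights above $\gamma$. Suppose
that $e_i\in E_i$, $\sigma_i\in\mathcal F^\gamma$, and that $e_i+\sigma_i$ is
bounded with a limit whose weights lie above $\gamma$. Then $e_i\to0$.
Otherwise, dividing by $\|e_i\|_{s_i}$ would give a nonzero limit with all
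weights both below and above $\gamma$.

Taking $\gamma$ just below a weight $a$, we can thus correct the
approximations to linear maps $\iota_i:A(Z)_{m,a}\to\mathcal F^aR_m$ with
$\iota_i\sigma\to\sigma$. By \eqref{eq:split}, they induce isomorphisms onto
$\gr^aR_m$ for large $i$. For homogeneous $\sigma,\sigma'$, write
$\iota_i\sigma\cdot\iota_i\sigma'-\iota_i(\sigma\sigma')=\iota_i\tau_i$
modulo terms of higher valuation. The left side tends to zero. The same
observation, with $\gamma$ just above the weight of $\sigma\sigma'$, gives
$\tau_i\to0$. Hence $A(Z)$ is a limit of the graded ring. In case (i),
$\lambda$ is optimal by Proposition~\ref{prop:semistable} and
Lemma~\ref{lem:semistable}(iv).
\end{proof}

\begin{proposition}\label{prop:tangent}
If the germ of an admissible flow is of class 1 or 2, then each tangent flow
$Z$ is smooth and biholomorphic to the model of the germ. The bigraded ring
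$A(Z)$ depends only on the model.
\end{proposition}

\begin{proof}
Suppose first that the germ is that of a model, with algebraic ring $A$. By
Proposition~\ref{prop:unique}, its optimal valuation is invariant under all
automorphisms of the germ. As $A$ is dense in $R$, Lemma~\ref{lem:rigid}
shows that it is a central grading and that $\gr_\lambda R=A$.

This applies to $Q_3\times\C^{n-3}$. Indeed, this germ occurs in the product
of $\{\sum_{j=0}^2z_jx_j^2=0\}\subset\PP^2\times\PP^2$ with a torus, for a
flow collapsing the conics. By symmetry, $\lambda(x_1)=\lambda(x_2)$ and
$\lambda(z_1)=\lambda(z_2)=c$. Apply Lemma~\ref{lem:semistable}(i) to the
grading in which $z_1,z_2$ have value $1$, $x_0$ has value $1/2$, and the
other variables have value $0$. The mean tends to $2/c$, and $\Omega$ has
value $3/2$. So $c=4/3$. In the same way, $\lambda(z_j)=1$ for $j\ge3$.

Now give these weights to the coordinates of the germ (c) in
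Proposition~\ref{prop:curves}. Every monomial of $b$ has weight at least
$2>4/3$. So the initial form of the equation is that of $Q_3$, and we obtain
a valuation with the semistable graded ring just found. By
Proposition~\ref{prop:unique}, it is the valuation of the flow.

In all cases $A(Z)$ is a limit of the ring of the model with a central
weight. Propositions~\ref{prop:semistable}, \ref{prop:reductive}
and~\ref{prop:closed} show that the two rings are isomorphic. So
$Z=\operatorname{Proj}A(Z)$ is the model, and $Z=Z^\circ$.
\end{proof}

\begin{remark}\label{rem:density}
For $Q_4$ the same computation gives $\lambda(z_j)=6/5$. By
Proposition~\ref{prop:semistable}, the densities $e^{\bar f-n}$ of the
shrinkers on $Q_3$ and $Q_4$ are $9/(8e)$ and $125/(108e)$.
\end{remark}

Fix one of the two classes. Let $\mathcal K$ be the set of limit shrinkers
whose bigraded ring is one of the finitely many rings that
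Proposition~\ref{prop:tangent} assigns to this class. A point $(x,t)$ of the
closed flow is \emph{$N$-good} if, for $\hat\omega=\omega(t)/|t|$ and some
$r\in[1,N]$, the following hold on $B_{\hat\omega}(x,r+2C_0+3)$.
\begin{enumerate}[label=(\arabic*)]
\item $|\Rm|\le N$, and $\hat\omega-\Ric=\ddb u$ with $|u|\le N$.
\item There is a holomorphic map $P$ to $\C^n$ in class 1, or to $\C^2$ in
class 2, with $P(x)=0$, $|P|+|\partial P|\le N$, and $|P|\ge1/N$ on the
sphere of radius $r$.
\item In class 1, every real $4$-cycle in $B(x,r)$ bounds in $X$. In
class 2, $\sup_{B(x,r)}|dP_1\wedge dP_2|\ge1/N$.
\end{enumerate}

\begin{lemma}\label{lem:propagate}
Let $(x_i,t_i)$ be $N$-good with $t_i\to0$, and rescale $t_i$ to $-1$. A
subsequence converges smoothly, near $x_i$ and on $(-1,0)$, to an admissible
flow whose germ is in the given class.
\end{lemma}

\begin{proof}
Let $w$ solve the heat equation on $X$ with $w(-1)=d_{\hat\omega}(x_i,\cdot)$.
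Then $|\nabla w|\le1$, and $|w-w(-1)|\le C_0$ by \eqref{eq:E2}. A suitable
function $\eta$ of $w$ equals $1$ on $B(x_i,r+1)$, is supported in
$B(x_i,r+2C_0+3)$, and satisfies $|\partial\eta|+|\Box\eta|\le C$ on
$[-1,0)$. We have
\[
 \omega(t)=|t|\hat\omega+\ddb\psi,\qquad
 \psi=(1+t)u+\int_{-1}^t\log\frac{\omega^n}{\hat\omega^n}\,dt' .
\]
On $[-1,-\eps]$, both $\psi$ and $\partial_t\psi$ are bounded by
\eqref{eq:E1}. Put $S=\tr_\omega\hat\omega$. The Schwarz inequality gives
$\Box\log S\le CS$, and $\Box\psi\ge\eps S-C$. For large $A$,
\[
 \Box\bigl(\log(\eta^2S)-A\psi\bigr)\le-S+C\eta^{-2}.
\]
The maximum principle bounds $\eta^2S$. As the volume forms are comparable,
$\omega(t)$ and $\hat\omega$ are uniformly equivalent on
$B(x_i,r+1)\times[-1,-\eps]$. Bounded curvature and noncollapsing provide
holomorphic charts of uniform size for $\hat\omega$. In them, the interior
estimates of Sherman--Weinkove \cite{ShW} bound all derivatives of
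$\omega(t)$ on compact subintervals of $(-1,0)$. This gives the smooth
limit.

Since $\Box|P|^2=-|\partial P|^2$ and
$\Box|\partial P|^2=-|\nabla\partial P|^2$, the function
$\eta^2|\partial P|^2+C|P|^2$ is a subsolution for large $C$. So
$|\partial P|$ is bounded up to time $0$. The maps $P$ and the functions
$U=u+\int_{-1}^t(n-|t'|\Sc)\,dt'$ subconverge. By (2), the limit map is
proper from $B(x,r)\cap\{|P|<1/N\}$ to a ball. Shrink and dilate this ball,
and keep the component of $x$. The result is an admissible flow. In class 1,
condition (3) gives $\int\omega^2=0$ on every $4$-cycle, so the projective
fibre contains no surface. In class 2, it shows that the base is a surface.
\end{proof}

\begin{lemma}\label{lem:good}
There is $N$ such that, whenever the closed flow rescaled at $(x_i,t_i)$
converges to an element of $\mathcal K$, the points $(x_i,t_i)$ are $N$-good
for large $i$.
\end{lemma}

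\begin{proof}
Fix such a sequence, with smooth limit $Z$. By \eqref{eq:E3}, any limit $x$
of the $x_i$ has $f(\varphi_sx)\le C_0$ for all $s$, so $\pi(x)=0$. Choose
$r$ with $\pi^{-1}(0)\subset B(x,r-1)$ for all such $x$.
Lemma~\ref{lem:approx}, applied to the components of $\pi$, gives (1), (2)
and the condition for class 2, for some $N$. A model of class 1 has the
homotopy type of its central fibre, and so have the large sublevel sets of
$f$. This gives (3). By Lemma~\ref{lem:propagate}, $Z$ is admissible near
its central fibre.

Suppose that no $N$ works for all sequences. For each $N$, take points that
are not $N$-good and converge to some $Z_N\in\mathcal K$. We may assume that
the $Z_N$ have the same ring. A diagonal sequence of these points converges
to a limit shrinker $Z$. By self-similarity, also $(Z_N,s_N)\to Z$ if $s_N$
grows fast enough. Propositions~\ref{prop:twostep}(ii)
and~\ref{prop:closed} give $Z\in\mathcal K$. By the first paragraph, the
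diagonal sequence is eventually $N_0$-good for a fixed $N_0$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We prove \eqref{eq:typeI} whenever all germs over $K$ are of class 1, or all
are of class 2. Let $N$ be as in Lemma~\ref{lem:good}. Suppose that
$x_i\in\Phi^{-1}(K)$ and
\begin{equation}\label{eq:bad}
 |t_i|\,|\Rm|(x_i,t_i)\longrightarrow\infty .
\end{equation}
We pass to subsequences freely.

\step{A good scale exists.}
Without rescaling, $(X,\omega(t),x_i,\nu^{x_i})$ converges to a flow which
is admissible near a fibre over $K$. By Proposition~\ref{prop:tangent}, it
has a tangent flow in $\mathcal K$. This tangent flow is the limit of a
diagonal sequence $(x_i,t_i'')$, in which $t_i''\to0$ as slowly as we wish.
So there are $N$-good points $(x_i,t_i'')$ with $|t_i''|\ge2|t_i|$.

\step{The last good scale.}
Let $\tau_i$ be the infimum of $|t|$ over the $N$-good points $(x_i,t)$ with
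$|t|\ge2|t_i|$. Choose such a point $(x_i,t_i')$ with $|t_i'|\le2\tau_i$.
Lemma~\ref{lem:propagate} gives a smooth admissible limit at the scale
$|t_i'|$, with germ in the same class. In view of \eqref{eq:bad}, this forces
$t_i/t_i'\to0$. By Proposition~\ref{prop:tangent}, the new limit also has a
tangent flow in $\mathcal K$. A diagonal sequence and Lemma~\ref{lem:good}
give $N$-good points $(x_i,t_i^*)$ with $|t_i^*|\ge2|t_i|$ and
$t_i^*/t_i'\to0$. This contradicts the definition of $\tau_i$, and
\eqref{eq:typeI} follows.

The description of the limits at a fixed point is
Proposition~\ref{prop:tangent}, together with \eqref{eq:E3}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:range}]
The case $n=2$ is \cite[Theorem~1.1]{XuZhou}; see also \cite{CCHZ,XZ}. If
$(n,k)=(3,1)$, every germ is of class 2, and the preceding proof applies
with $K=Y$.

For the converse, take the Fano manifolds $X'\to\PP^1$ and $X''\to\PP^3$ of
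Proposition~\ref{prop:examples}. Start the flow from any K\"ahler metric in
$2\pi(c_1+\Phi^*H)$, where $H$ is the hyperplane class. Then $T=1$, and
$(n,k)$ is $(3,2)$ and $(4,1)$ respectively. Let $Z$ be a tangent flow at a
point of $S$. By Propositions~\ref{prop:unique}, \ref{prop:examples}
and~\ref{prop:twostep}, $A(Z)$ is a limit of $A(X_0)$. Thus $Z$ is a flat
limit of $X_0$. The variety $X_0$ has a singular point in its central fibre,
and the central fibres form a proper family. So $Z$ is singular. A Type~I
bound would make $Z$ smooth, so both flows are of Type~II.

Miao--Tian \cite[Theorem~1.1]{MT} give Type~II flows with $(n,k)=(3,3)$. A
product with a flat elliptic curve changes $(n,k)$ to $(n+1,k)$. A product
with a round sphere that becomes extinct at time $T$ changes it to
$(n+1,k+1)$. These operations produce all the remaining pairs.
\end{proof}

\end{document}
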